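\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hypothesis*}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}

\title{Gaussian estimates from Fokker--Planck equations and applications
to the fast diffusion equation started from white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $\partial_tu=\Delta(|u|^{m-1}u)$, $m>0$, on the $d$-dimensional
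torus, with a spatial white noise as initial condition. We show that the
equation regularizes the noise if and only if $m>(d-4)/d$. In that range the
solutions with mollified data converge strongly, along deterministic
subsequences, to solutions which are measurable functions of the noise and
have exact size $t^{-d/(4+d(m-1))}$. For $m<(d-4)/d$ the noise does not move.
The results extend to Gaussian fields of regularity $-\gamma$,
$d/2\le\gamma<d/2+1$, although for $m\ne1$ the deterministic solution map is
nowhere continuous below regularity $-2$. The limit is proved to be unique if
$\gamma<2$, and for every $\gamma$ if an arbitrarily sparse sequence of
frequency bands is deleted from the noise. The proofs rest on Gaussian
estimates which hold uniformly over monotone nonlinearities.
\end{abstract}

\noindent\textbf{Keywords:} Fokker--Planck; fast diffusion; porous medium;
white noise; random initial data.\\
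\textbf{MSC 2020:} 35K65; 35K67; 35Q84; 35R60; 60E15; 60H30.

\section{Introduction}

This article has three components.
\begin{description}
\item[i)] Estimates for $\partial_tu=\Delta\beta(u)$ with Gaussian initial
data, which do not depend on the monotone function $\beta$.
\item[ii)] Their application to the fast diffusion and porous medium equations
started from white noise, or from rougher Gaussian fields.
\item[iii)] A counterexample showing that ii) cannot be obtained by extending
the deterministic solution map by continuity.
\end{description}

We work on $\T=\R^d/\mathbb Z^d$, and $u^m$ stands for $|u|^{m-1}u$. The
problem is
\begin{equation}\label{PME}
\partial_tu=\Delta(u^m),\quad t>0,\qquad u(0,\cdot)=\xi .
\end{equation}
It is the fast diffusion equation for $m\in\,]0,1[$ and the porous medium
equation for $m>1$. The difference of two solutions solves the Fokker--Planck
equation
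\begin{equation}\label{FP}
\partial_tz=\Delta(az),
\end{equation}
where $a\ge0$ may vanish, be unbounded and have no regularity. Belaribi and
Russo \cite{BR}, following \cite{BC,BRR}, proved uniqueness for \eqref{FP} in
an $L^2$ class by an $H^{-1}$ estimate which uses only the sign of $a$. They
applied it to the fast diffusion equation with a Dirac mass as initial
condition.

How singular may the initial condition be? For non-negative measures the answer
is classical, see \cite{Pi,HP,Va}. In particular a Dirac mass is regularized
exactly when $m>(d-2)/d$ \cite{BF}. Beyond measures there is the $H^{-1}$
theory of \cite{Br}, and the maximum principle handles Laplacians of continuous
functions (Lemma \ref{potential} below). Some special solutions, such as the
dipole \cite{HV}, are also known. The maximum principle covers white noise if
$d\le3$. None of these results covers it if $d\ge4$, and
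Proposition \ref{wild} explains why. For $m\neq1$ and $d\geq4$ one can
approximate the noise by smooth functions, in all the H\"older--Besov spaces
which contain it, so that the solutions converge to the solution with
\emph{any} prescribed smooth datum of the same mean.

We show that mollification behaves much better. Let $\xi$ be a white noise and
let $u_\eps$ solve \eqref{PME} with $\xi$ mollified at scale $\eps$.
Theorems \ref{exist} and \ref{frozen}, our main results, give the following
dichotomy in every dimension.
\begin{itemize}
\item If $m>(d-4)/d$, the family $(u_\eps)$ is strongly precompact on the
original probability space. Every limit $u$ solves \eqref{PME} for $t>0$, tends
to $\xi$ almost surely as $t\to0$, and satisfies, for small $t$,
\[
\big(\E\|u(t)\|_{L^p}^p\big)^{1/p}\asymp t^{-\frac{d}{4+d(m-1)}},
\qquad 1\le p<\infty .
\]
\item If $m\le(d-4)/d$, then $\E\|u_\eps(t)\|_{L^1}\to\infty$ for every $t$.
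If $m<(d-4)/d$, then $u_\eps(t)\to\xi$ for every $t$.
\end{itemize}
So for $(d-4)/d<m\le(d-2)/d$ the equation regularizes white noise but not a
single Dirac mass. The decay exponent is the one predicted by the scaling
argument of Toussaint and Wilczek \cite{TW}; see \cite{Kr} for such arguments
with density-dependent diffusivity. The theorems also cover fractional
derivatives of white noise of any order $s<1$. These lie beyond the
deterministic theory already for $d=3$, $s\ge1/2$. Corollary \ref{selfsim}
provides a self-similar solution on $\R^d$, the white noise counterpart of
Barenblatt's solution.

Our uniqueness result is less complete. Theorem \ref{unique} shows that the
whole family converges, to a limit independent of the mollifier, once an
arbitrarily sparse sequence of frequency bands is removed from the noise. This
does not improve the regularity of the noise. For the unmodified white noise in
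dimension $d\ge4$ we do not prove that the limit is unique.

Random data have been used to go below deterministic thresholds for dispersive
equations, see e.g.\ \cite{BT}, and for subcritical semilinear heat equations
\cite{CM1,CM2}; the last paper is based on the spectral gap inequality. The
Allen--Cahn equation with critical or supercritical data is studied in
\cite{HLR,GRZ,PY}. All these equations have a linear leading part. For
$m\neq 1$, equation \eqref{PME} has none, and on $\R^d$ it has a scaling
symmetry which preserves white noise. Thus the problem is not perturbative at
any scale.

The idea of the proof is as follows. The derivative of $\int\phi\,u(t)$ with
respect to the initial datum is the solution $\zeta$ of the backward equation
dual to \eqref{FP}. The estimate of \cite{BR}, in dual form, bounds
$\|\nabla\zeta\|_{L^2}$. Hence high frequencies of the noise have little
influence, and this gives strong compactness. There is no corresponding
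contraction in $L^2$. However, for $\phi\ge0$ one has
$\int\zeta^2\le\|\phi\|_\infty\int\zeta$, and $\int\zeta$ is the derivative of
$\int\phi\,u(t)$ when a constant is added to the datum. The logarithmic Sobolev
inequality then becomes a transport inequality in two variables, which can be
integrated exactly. Trading the Laplace variable for a shift of the density is
reminiscent of the identities used for exactly solvable growth models in
\cite{EJS}.

Section \ref{sec:prelim} collects notation and classical facts.
Section \ref{sec:FP} proves the estimates for general $\beta$, and
Section \ref{sec:basic} draws their consequences for \eqref{PME}. The main
results are stated and proved in Section \ref{sec:main}, except for the
counterexample, whose proof is in the Appendix.

\section{Preliminaries}\label{sec:prelim}

For $k\in2\pi\mathbb Z^d$ we set $e_k(x)=e^{ik\cdot x}$,
$\hat f(k)=\int fe_{-k}$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. The projection
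on $|k|\le N$ is $\Pi_N$. We write $\langle\phi,f\rangle=\int\phi f$ and
$\|\cdot\|_p$ for the norm of $L^p(\T)$. For a random field $v$ we put
$\tn v_p=(\E\|v\|_p^p)^{1/p}$, and we use the same symbol for random variables.
This is the $L^p$ norm for $\mathbf P=\mathbb P\otimes dx$.

We fix an even smooth probability density $\varphi$ supported in $\{|x|<1/2\}$,
and for $\ell\in\,]0,1]$ we regard
$\varphi_\ell=\ell^{-d}\varphi(\cdot/\ell)$ as a function on $\T$. Positive
constants $c,C$ may change from line to line. Unless otherwise stated they
depend only on $d$, $m$, the exponent $s$ below and the integrability exponents
involved.

\begin{definition}
Let $\eta$ be a real white noise on $\T$. A \emph{smooth Gaussian field} is
$f=\sum_k\lambda_k\hat\eta(k)e_k$, where $(\lambda_k)$ is real, even and
rapidly decreasing. Its \emph{spectrum} is $Q(k)=\lambda_k^2$. We set
$\mathcal F_N=\sigma(\hat\eta(k),|k|\le N)$.
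\end{definition}

Such a field is stationary, i.e.\ its law is translation invariant. The Fourier
coefficients of a square integrable stationary field are orthogonal in
$L^2(\Omega)$, and centered for $k\ne0$.

For a Lipschitz function $F$ of a standard Gaussian vector we use the
dimension-free inequalities \cite{Le1,Ps}
\begin{equation}\label{gauss}
\tn{F-\E F}_p\le C_p\tn{\nabla F}_p\quad(p\ge2,\ C_2=1),\qquad
\operatorname{Ent}(e^{\lambda F})\le
\frac{\lambda^2}2\,\E\big[|\nabla F|^2e^{\lambda F}\big].
\end{equation}

Let $\beta:\R\to\R$ be continuous and non-decreasing, with $\beta(0)=0$. For
$f\in L^\infty$, let $S_tf$ be the unique bounded distributional solution of
$\partial_tu=\Delta\beta(u)$, $u(0)=f$, in $C([0,\infty[;L^1)$. The following
facts are classical \cite{BC,BeC,Br,Va}; their proofs carry over to the torus.
\begin{description}
\item[(S1)] $S_t$ preserves order, constants and the integral, and commutes
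with translations. It is a contraction in $L^1$, to which it extends. The norm
$\|S_tf-\rho\|_p$ is non-increasing in $t$ for all $\rho\in\R$ and
$p\in[1,\infty]$.
\item[(S2)] If $\beta_n\to\beta$ locally uniformly, the corresponding solutions
converge in $C([0,T];L^1)$. If $\beta$ is \emph{regular}, i.e.\ smooth with
$\beta'>0$, smooth data give smooth solutions, which depend smoothly on the
data.
\item[(S3)] If $\int f=\int g$, then
$\|S_tf-S_tg\|_{H^{-1}}\le C\|f-g\|_{H^{-1}}$.
\item[(S4)] If $\beta(u)=u^m$, $p\ge3$ and $\bar p=p+m-1$, then
$u(t)=S_tf$ satisfies
\[
\|u(t)\|_p^p+c\int_\tau^t\|\nabla(u^{\bar p/2})(r)\|_2^2\,dr\le\|u(\tau)\|_p^p,
\qquad 0\le\tau\le t .
\]
\end{description}

For $\mu\in\R$ and periodic $\psi$ with $\Delta\psi\in L^\infty$, we define the
potential
\[
T_t^\mu\psi=\psi+\int_0^t\beta\big(S_r(\mu+\Delta\psi)\big)\,dr .
\]
Then $T^\mu$ is a semigroup and $\mu+\Delta T^\mu_t\psi=S_t(\mu+\Delta\psi)$.

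\begin{lemma}\label{potential}
Let $\mu\le\mu'$ and $x_0\in\R^d$. If
$\psi\le\psi'+\frac{\mu'-\mu}{2d}|x-x_0|^2$ on $\R^d$, then
$T^\mu_t\psi\le T_t^{\mu'}\psi'+\frac{\mu'-\mu}{2d}|x-x_0|^2$ for all $t$. In
particular $T^\mu_t$ is a contraction for the supremum norm.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{potential}]
Suppose that $\beta$ is regular and the data are smooth. The difference $Z$ of
the two sides is bounded above and solves $\partial_tZ=a\Delta Z$, where $a$ is
a bounded difference quotient of $\beta$. So the maximum principle applies. The
general case follows by mollification, (S1) and (S2).
\end{proof}

\section{Gaussian estimates from the Fokker--Planck equation}\label{sec:FP}

Let $a>0$ be smooth on $[0,t]\times\T$, and let
$dX_r=\sqrt{2a(r,X_r)}\,dW_r$. We set $P\phi(x)=\E_x\phi(X_t)$. Every smooth
solution of \eqref{FP} satisfies
$\langle\phi,z(t)\rangle=\langle P\phi,z(0)\rangle$.

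\begin{lemma}\label{linear}
Let $z$ solve \eqref{FP} with $z(0)=1$. For every smooth $\phi$ and every $k$,
\[
\|\nabla P\phi\|_2\le\|\nabla\phi\|_2,\qquad
\|Pe_k-e_k\|_2^2\le2|k|^2\int_0^t\!\!\int_{\T}az\,dx\,dr .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linear}]
We have $P\phi=\zeta(0)$, where $\partial_r\zeta+a\Delta\zeta=0$ and
$\zeta(t)=\phi$. The first inequality follows from
$\frac d{dr}\|\nabla\zeta\|_2^2=2\int a|\Delta\zeta|^2\ge0$, which is the dual
form of the identity used in \cite{BR}. Next, let $X_0$ be uniformly
distributed, so that $X_r$ has density $z(r)$ on $\T$. By Jensen's inequality,
$\|Pe_k-e_k\|_2^2\le\E|k\cdot(X_t-X_0)|^2=2|k|^2\,\E\int_0^ta(r,X_r)\,dr$.
\end{proof}

\begin{theorem}\label{universal}
Let $\beta$ be continuous, non-decreasing and of polynomial growth, with
$\beta(0)=0$. Let $f$ be a smooth Gaussian field with $Q(k)\le A+B|k|^2$, where
$A,B\ge0$. Set $u^\rho(t)=S_t(f+\rho)$ and $u=u^0$. The following statements
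hold for every $t\ge0$.
\begin{description}
\item[(a)] For every smooth $\phi\ge0$ and all $\lambda,\rho\in\R$,
\[
\E\,e^{\lambda\langle\phi,u^\rho(t)-\rho\rangle}\le
\exp\Big(\frac{\lambda^2}2\big(A\|\phi\|_\infty\|\phi\|_1
+B\|\nabla\phi\|_2^2\big)\Big).
\]
\item[(b)] For $k\ne0$ we have $\E|\hat u^\rho(t,k)|^2\le A+B|k|^2$, and
\[
\E\big|\hat u(t,k)-\E[\hat u(t,k)\mid\mathcal F_N]\big|^2
\le|k|^2\sup_{|l|>N}\frac{Q(l)}{|l|^2}.
\]
\item[(c)] For $\rho>0$, let
\[
\Sigma=\Sigma(t,\rho)=\frac1\rho\int_0^t\!\!\int_{\T}
\big(\beta(u^\rho)-\beta(u)\big)\,dx\,dr .
\]
Then, for $p\ge2$, every $k$ and every smooth $\phi$,
\begin{align}
\tn{\hat u(t,k)-\hat f(k)}_p&\le\rho+C|k|\,\tn{A\Sigma+B}_{p/2}^{1/2},
\label{c1}\\
\E|\langle\phi,u(t)-f\rangle|&\le\rho\|\phi\|_1
+2\|\nabla\phi\|_2\,(A\,\E\Sigma+B)^{1/2}.\label{c2}
\end{align}
The constant $C$ depends only on $p$.
\end{description}
\end{theorem}

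\begin{remark}
For a mollified white noise one may take $A=1$ and $B=0$. By (a), the mass of
$u(t)$ in any Borel set $E$ is then sub-Gaussian with variance factor $|E|$, as
for the white noise itself. This holds at all times and for every $\beta$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{universal}]
We may suppose that $\beta$ is regular and that $Q$ has finite support. Indeed,
approximate $\beta$ by regular functions with a common polynomial bound, and $f$
by $\Pi_nf$. All the solutions are bounded by $|\rho|+\sum_k|\hat f(k)|$, which
has all moments. So the inequalities pass to the limit by (S1), (S2), dominated
convergence and Fatou's lemma.

Now $f$ is a linear function of a finite-dimensional standard Gaussian vector.
Let $P^\rho$ be the operator $P$ associated with $a=\beta'(u^\rho)$, and let
$F=\langle\phi,u^\rho(t)\rangle$. The linearized equation is \eqref{FP}, so the
derivative of $F$ along a perturbation $h$ of the datum is
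$\langle P^\rho\phi,h\rangle$. Hence $F$ is Lipschitz in $\rho$ and in the
Gaussian vector, and
\begin{equation}\label{grad}
\partial_\rho F=\int P^\rho\phi,\qquad
|\nabla F|^2=\sum_lQ(l)\,|\widehat{P^\rho\phi}(l)|^2
\le A\|P^\rho\phi\|_2^2+B\|\nabla P^\rho\phi\|_2^2 .
\end{equation}

(a) Since $0\le P^\rho\phi\le\|\phi\|_\infty$, \eqref{grad} and
Lemma \ref{linear} give
\[
\tfrac12|\nabla F|^2\le A'\,\partial_\rho F+B',\qquad
A'=\tfrac12A\|\phi\|_\infty,\quad B'=\tfrac12B\|\nabla\phi\|_2^2 .
\]
Let $H(\lambda,\rho)=\lambda^{-1}\log\E e^{\lambda F}$. It extends continuously
to $\lambda=0$. By stationarity and conservation of mass,
$H(0,\rho)=\E F=\rho\|\phi\|_1$. For $\lambda\ne0$,
\[
\lambda^2\partial_\lambda H
=\frac{\operatorname{Ent}(e^{\lambda F})}{\E e^{\lambda F}},\qquad
\partial_\rho H=\frac{\E[\partial_\rho F\,e^{\lambda F}]}{\E e^{\lambda F}} .
\]
Therefore the second inequality in \eqref{gauss} yields
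\[
\partial_\lambda H\le A'\,\partial_\rho H+B' .
\]
So $y\mapsto H(y,\rho+A'(\lambda-y))-B'y$ is non-increasing. We compare its
values at $y=0$ and $y=\lambda$ and multiply by $\lambda$. For either sign of
$\lambda$ we obtain
\[
\lambda H(\lambda,\rho)\le\lambda(\rho+A'\lambda)\|\phi\|_1+B'\lambda^2,
\]
which is (a).

(b) Take $\phi=e_{-k}$; \eqref{grad} holds for complex $\phi$ by adding the real
and imaginary parts. We have $\E F=0$, $\|P^\rho\phi\|_2\le1$ and
$\|\nabla P^\rho\phi\|_2\le|k|$. The first claim follows from \eqref{gauss} with
$p=2$. For the second, we apply the same inequality conditionally on
$\mathcal F_N$, so that only the terms $|l|>N$ of \eqref{grad} appear.

(c) Consider the stationary field
$D=\frac1\rho\int_0^\rho(u^y(t)-y-f)\,dy$, which has zero integral. By (S1),
$\|u^y(t)-u(t)-y\|_1\le2y$, so
\begin{equation}\label{close}
\|u(t)-f-D\|_1\le\rho .
\end{equation}
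The function $z=\partial_yu^y$ solves \eqref{FP} with $a=\beta'(u^y)$ and
$z(0)=1$, and $az=\partial_y\beta(u^y)$. Put $\zeta^y=P^ye_{-k}-e_{-k}$. As in
\eqref{grad}, Jensen's inequality and Lemma \ref{linear} give
\[
|\nabla\hat D(k)|^2\le\frac1\rho\int_0^\rho
\big(A\|\zeta^y\|_2^2+B\|\nabla\zeta^y\|_2^2\big)dy\le|k|^2(2A\Sigma+4B).
\]
Since $\E\hat D(k)=0$, \eqref{c1} follows from \eqref{gauss} and \eqref{close}.
By orthogonality,
\[
\E\langle\phi,D\rangle^2=\sum_k|\hat\phi(k)|^2\,\E|\hat D(k)|^2
\le4\|\nabla\phi\|_2^2\,(A\,\E\Sigma+B).
\]
By stationarity and \eqref{close},
$\E|\langle\phi,u(t)-f-D\rangle|\le\rho\|\phi\|_1$. This proves \eqref{c2}.
\end{proof}

\section{Basic estimates for the fast diffusion and porous medium equations}
\label{sec:basic}

From now on $\beta(u)=u^m$ with $m>0$. We fix $s\in[0,1[$ and set
\begin{equation}\label{exponents}
\gamma=\frac d2+s,\qquad \kappa=m-1+\frac2\gamma .
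\end{equation}
A smooth Gaussian field is \emph{admissible} if
$Q(k)\le\langle k\rangle^{2s}$. By concavity of $y\mapsto y^s$,
Theorem \ref{universal} then applies with
\begin{equation}\label{AB}
A=R^{2s},\qquad B=R^{2s-2},\qquad\text{for every }R\ge1 .
\end{equation}
Taking instead the tangent to $y\mapsto(1+y)^s$ at $y=|k|^2$, we get from (b)
and conservation of mass
\begin{equation}\label{spectrum}
\E|\hat u(t,k)|^2\le\langle k\rangle^{2s}\qquad\text{for all }t\text{ and }k .
\end{equation}

In the rest of this section $\kappa>0$, $f$ is admissible, and
$U(t)=t^{-1/\kappa}$. No constant depends on $f$.

\begin{proposition}\label{upper}
For $p\in[1,\infty[$, $\rho\in\R$ and $t>0$,
\begin{equation}\label{up}
\tn{u^\rho(t)}_p\le C\big(1+|\rho|+U(t)\big).
\end{equation}
Moreover, for $\tau,\ell\in\,]0,1]$ and $|\rho|\le U(\tau)$,
\begin{equation}\label{small}
\frac2\tau\int_{\tau/2}^\tau\tn{u^\rho(t)-\varphi_\ell*u^\rho(t)}_2\,dt
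\le C\tau^{-C}\ell^{\,c}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{upper}]
We may take $p\ge3$. Let $\bar p=p+m-1$, $v=u^\rho(t)$ and
$\mathcal D(t)=\E\|\nabla(v^{\bar p/2})\|_2^2$. We apply
Theorem \ref{universal}(a) to the translates of $\varphi_\ell$, with $R=1/\ell$
in \eqref{AB}. This gives
\[
\tn{\varphi_\ell*v-\rho}_n\le C_n\ell^{-\gamma}\qquad\text{for every }n<\infty .
\]
Since $|y-y'|^{\bar p}\le C|y^{\bar p/2}-y'^{\,\bar p/2}|^2$, we also have
\begin{equation}\label{poinc}
\tn{v-\varphi_\ell*v}_{\bar p}^{\bar p}\le C\ell^2\mathcal D(t).
\end{equation}
We combine these by a weak type argument, as in \cite{Le2}. For $K>0$,
\[
\mathbf P(|v-\rho|>2K)\le C_n(\ell^{\gamma}K)^{-n}
+C\ell^2\mathcal D(t)K^{-\bar p}.
\]
Let $L=\max(1,\mathcal D(t)^{1/(p+\kappa)})$, and note that
$p+\kappa=\bar p+2/\gamma$. Fix $\theta\in\,]0,1[$ with
$2\theta/\gamma<\kappa$, and then $n>p/\theta$. For $y\ge1$ we choose $K=yL$ and
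$\ell^{-\gamma}=Ly^{1-\theta}$. We obtain
\[
\mathbf P(|v-\rho|>2yL)\le Cy^{-\theta n}+Cy^{-(p+\kappa-2\theta/\gamma)} .
\]
Both exponents exceed $p$. So $N(t)=\tn{u^\rho(t)}_p$ satisfies
\[
N(t)\le C_0\big(1+|\rho|+\mathcal D(t)^{1/(p+\kappa)}\big).
\]
By (S4), $N$ is non-increasing and $(N^p)'\le-c\mathcal D$ almost everywhere.
Suppose that $N(t)>2C_0(1+|\rho|)$. Then $\mathcal D\ge cN^{p+\kappa}$ on
$[0,t]$, so the non-decreasing function $N^{-\kappa}$ has derivative at least
$c$ almost everywhere there. Hence $N(t)^{-\kappa}\ge ct$, and \eqref{up}
follows.

For $p=3$, (S4) and \eqref{up} give
$\int_{\tau/2}^\tau\mathcal D\le CU(\tau)^3$. By \eqref{poinc} and H\"older's
inequality, the left-hand side of \eqref{small} is at most
$C(\ell^2U(\tau)^3/\tau)^{1/(m+2)}$.
\end{proof}

We set $\delta=1-m$ if $m\le1$, and $\delta=\min(1/2,1/\gamma)$ if $m>1$. In
both cases $0\le\delta<2/\gamma$. We define $\sigma(t,\rho)>0$ by
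\[
\sigma(t,\rho)^2=U(t)^{-2/\gamma}\,\big(U(t)/\rho\big)^{\delta}.
\]

\begin{lemma}\label{Sigma}
For $p\in[1,\infty[$, $t\in\,]0,1]$ and $0<\rho\le U(t)$, we have
$\tn{\Sigma(t,\rho)}_p\le C\sigma(t,\rho)^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Sigma}]
The function $u^\rho-u$ is non-negative and has integral $\rho$. Let $y\ge y'$.
If $m\le1$, then $y^m-y'^{\,m}\le2(y-y')^m$. Jensen's inequality gives
$\Sigma\le2t\rho^{m-1}=2\sigma^2$.

If $m>1$, then $y^m-y'^{\,m}\le m(y-y')^{1-\delta}(|y|+|y'|)^{m-1+\delta}$. By
H\"older's inequality in $x$,
\[
\Sigma\le m\rho^{-\delta}\int_0^t
\big\||u^\rho(r)|+|u(r)|\big\|_{(m-1+\delta)/\delta}^{m-1+\delta}\,dr .
\]
We use \eqref{up} and $m-1+\delta<\kappa$ to conclude that
$\tn\Sigma_p\le C\rho^{-\delta}t\,U(t)^{m-1+\delta}=C\sigma^2$.
\end{proof}

\begin{proposition}\label{trace}
If $t\in\,]0,1]$, $0<\rho\le U(t)$ and $\sigma(t,\rho)\le1$, then
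\begin{equation}\label{tr1}
\E|\langle\phi,u(t)-f\rangle|\le\rho\|\phi\|_1
+C\sigma(t,\rho)^{1-s}\|\nabla\phi\|_2 .
\end{equation}
Moreover, for $p$ large enough and $T\le1$,
\begin{equation}\label{tr2}
\E\sup_{0<t\le T}\|u(t)-f\|_{H^{-d-2}}^p\le CT .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{trace}]
Inequality \eqref{tr1} follows from \eqref{c2}, Lemma \ref{Sigma} and
\eqref{AB} with $R=1/\sigma$.

Let $g(t)=\|u(t)-f\|_{H^{-d-2}}$. We choose $\rho=U(t)^{-\alpha}$, where
$\alpha>0$ and $(1+\alpha)\delta<2/\gamma$. Then $\rho$ and $\sigma$ are both
positive powers of $t$. We use \eqref{c1} with $R=1/\sigma$ and sum over $k$.
This gives $\tn{g(t)}_p\le C_pt^{c_0}$, with $c_0>0$ independent of $p$.
Besides, $g(0)=0$ and $|g'|\le\|u^m\|_2$. By H\"older's inequality and
\eqref{up},
\[
\E\sup_{t\le T}g(t)^p\le p\int_0^T\E\big[g^{p-1}\|u^m\|_2\big]dt
\le C\int_0^Tt^{c_0(p-1)-m/\kappa}\,dt .
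\]
It suffices to take $c_0(p-1)\ge m/\kappa$.
\end{proof}

The next result says that a high frequency noise does not affect a bounded
solution, although its amplitude may be arbitrarily large.

\begin{proposition}\label{stable}
Let $\tau\in\,]0,1]$, $1\le K\le U(\tau)$ and $M\ge1$. Suppose that $Q(k)=0$ for
$|k|\le M$. Then every deterministic $h$ with $\|h\|_\infty\le K$ satisfies
\[
\E\sup_{t\ge\tau}\|S_t(h+f)-S_th\|_{H^{-1}}
\le C\big(K\tau^{c}+\tau^{-C}M^{-c}\big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{stable}]
We have $Q(k)\le2M^{2s-2}|k|^2$ and $\int u^\rho=\rho$. So
Theorem \ref{universal}(b) gives
\[
\tn{\varphi_\ell*u^\rho(t)-\rho}_2^2\le CM^{2s-2}\ell^{-d-2}.
\]
We take $\ell=M^{-(1-s)/(d+2)}$, and use \eqref{small} and the monotonicity of
$\|u^\rho(t)-\rho\|_2$. It follows that
\[
\tn{u^\rho(\tau)-\rho}_2\le\Theta:=C\tau^{-C}M^{-c},\qquad|\rho|\le K .
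\]
Let $v(t)=S_t(h+f)$ and $G=v(\tau)-u(\tau)-h$. Both $v$ and $u$ lie between
$u^{-K}$ and $u^K$. Hence $\E\|G\|_2\le2K+3\Theta$. Also $G=\Delta V$, where
$V=\int_0^\tau(\beta(v)-\beta(u))\,dt$. By the symmetry $f\to-f$ and
Lemma \ref{Sigma},
\[
\E\|V\|_1\le\E\int_0^\tau\!\!\int\big(\beta(u^K)-\beta(u^{-K})\big)
=2K\,\E\Sigma(\tau,K)\le CK\tau^{c_1},
\]
where $c_1=(2/\gamma-\delta)/\kappa>0$. Splitting the frequencies at $R\ge1$, we
have
\[
\|G\|_{H^{-1}}\le CR^{d/2+1}\|V\|_1+R^{-1}\|G\|_2 .
\]
With $R=\tau^{-c_1/(d+2)}$ we obtain
$\E\|v(\tau)-h\|_{H^{-1}}\le CK\tau^c+4\Theta$. The case $f=0$ gives the same
bound for $S_\tau h-h$. We conclude by (S3).
\end{proof}

\section{The equation started from white noise}\label{sec:main}

We keep the notation \eqref{exponents}, now with $\kappa$ of either sign. Let
$q:2\pi\mathbb Z^d\to[-1,1]$ be even. Let $\chi:\R^d\to[-1,1]$ be even,
continuous and rapidly decreasing, with $\chi(0)=1$. We set
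\[
\xi=\sum_kq(k)\langle k\rangle^s\hat\eta(k)e_k,\qquad
\xi_\eps=\sum_k\chi(\eps k)\hat\xi(k)e_k,\qquad u_\eps(t)=S_t\xi_\eps .
\]
Each $\xi_\eps$ is admissible. Almost surely $\xi$ belongs to the
H\"older--Besov space $\mathcal C^{-\alpha}$ for all $\alpha>\gamma$. White
noise is the case $q\equiv1$, $s=0$, in which $\kappa>0$ means $m>(d-4)/d$.

\begin{definition}
A process $(u(t))_{t>0}$ is a \emph{limit solution} of \eqref{PME} if, along
some deterministic sequence $\eps_n\to0$,
\[
\E\sup_{t\ge\tau}\|u_{\eps_n}(t)-u(t)\|_p^p\to0
\qquad\text{for all }\tau>0,\ p\in[1,\infty[ .
\]
\end{definition}

A limit solution is a measurable function of $\xi$. Almost surely it satisfies
$u(t)=S_{t-\tau}u(\tau)$ for $0<\tau\le t$, and it solves
$\partial_tu=\Delta(u^m)$ in the sense of distributions for $t>0$.

\begin{theorem}\label{exist}
Suppose that $m>1-2/\gamma$. Then every sequence $\eps_n\to0$ has a subsequence
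which defines a limit solution. Every limit solution has the following
properties.
\begin{description}
\item[(i)] Almost surely $u(t)\to\xi$ in $H^{-d-2}$ as $t\to0$.
\item[(ii)] $\tn{u(t)}_p\le Ct^{-1/\kappa}$ for $t\le1$ and $p\in[1,\infty[$.
\item[(iii)] If $q\equiv1$, there is $t_0>0$ such that
$\tn{u(t)}_1\ge c\,t^{-1/\kappa}$ for $t\le t_0$.
\end{description}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{exist}]
1) We show that, for fixed $t$ and $k$, the family $(\hat u_\eps(t,k))_\eps$ is
precompact in $L^2(\Omega)$. The argument is an elementary form of the criterion
of \cite{DMN}. By Theorem \ref{universal}(b),
\begin{equation}\label{influence}
\E\big|\hat u_\eps(t,k)-\E[\hat u_\eps(t,k)\mid\mathcal F_N]\big|^2
\le2|k|^2N^{2s-2},\qquad N\ge1 .
\end{equation}
Since $s<1$, it is enough to treat the conditional expectations for fixed $N$.
These are functions of one finite-dimensional Gaussian vector. By the $L^1$
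contraction they have a common Lipschitz constant, and by \eqref{spectrum} they
are bounded in $L^2(\Omega)$. Thus they have a common bound of linear growth.
The Arzel\`a--Ascoli theorem and dominated convergence prove the claim.

2) We extract a subsequence along which $\hat u_\eps(t,k)$ converges in
$L^2(\Omega)$ for all $k$ and all rational $t>0$. By \eqref{up}, the maps
$t\mapsto\hat u_\eps(t,k)\in L^2(\Omega)$ are locally Lipschitz on $]0,\infty[$,
uniformly in $\eps$. So the convergence holds for all $t>0$.

By \eqref{spectrum}, for each $\ell$ the fields $\varphi_\ell*u_\eps(t)$
converge in $L^2(\mathbf P)$ and are bounded there uniformly in $t$. We use
\eqref{small} and let $\ell\to0$. Together with the $L^1$ contraction, this
gives, for $\tau\le1$ and along the subsequence,
\[
\E\sup_{t\ge\tau}\|u_\eps(t)-u_{\eps'}(t)\|_1
\le\frac2\tau\int_{\tau/2}^\tau\tn{u_\eps(t)-u_{\eps'}(t)}_1\,dt\to0 .
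\]
Moreover $\sup_{t\ge\tau}\|u_\eps(t)\|_{2p}=\|u_\eps(\tau)\|_{2p}$ is bounded in
$L^{2p}(\Omega)$. By interpolation we obtain a limit solution.

3) Item (ii) follows from \eqref{up}. Since $\xi_\eps\to\xi$ in
$L^2(\Omega;H^{-d-2})$, Fatou's lemma shows that \eqref{tr1} and \eqref{tr2}
hold for every limit solution, with $f=\xi$. The second inequality implies (i).

4) Let $q\equiv1$. For $L\le1$, the Gaussian variable
$\langle\varphi_L,\xi\rangle$ has variance
$\sum_k\langle k\rangle^{2s}|\hat\varphi(Lk)|^2\ge cL^{-2\gamma}$. So
$\E|\langle\varphi_L,\xi\rangle|\ge3c_1L^{-\gamma}$ for some $c_1\in\,]0,1]$.
We apply \eqref{tr1} with
\[
\phi=\varphi_L,\qquad L=K\,U(t)^{-1/\gamma},\qquad\rho=c_1L^{-\gamma},
\]
where $K\ge1$. Then $\rho\le U(t)$,
$\|\nabla\varphi_L\|_2=CL^{-d/2-1}$ and
$\sigma=c_1^{-\delta/2}K^{\gamma\delta/2-1}L$. Since $\gamma\delta<2$, we can
fix $K$ so large that $\sigma\le L$ and the last term of \eqref{tr1} is at most
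$c_1L^{-\gamma}$. For $t$ so small that $L\le1$, stationarity now gives
\[
\tn{u(t)}_1\ge\E|\langle\varphi_L,u(t)\rangle|\ge c_1L^{-\gamma}
=c_1K^{-\gamma}t^{-1/\kappa}.\qedhere
\]
\end{proof}

The condition on $m$ is sharp.

\begin{theorem}\label{frozen}
Let $q\equiv1$, $0<m\le1-2/\gamma$ and $t>0$.
\begin{description}
\item[(i)] $\liminf_{\eps\to0}\eps^\gamma\,\E\|u_\eps(t)\|_1>0$, and
$\|u_\eps(t)\|_1$ is not bounded in probability along any sequence $\eps\to0$.
In particular there is no limit solution.
\item[(ii)] If $m<1-2/\gamma$, then $u_\eps(t)\to\xi$ in
$L^2(\Omega;H^{-\alpha})$ for every $\alpha>\gamma$.
\end{description}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{frozen}]
Here $\eps$ is small and the constants may depend on $\chi$, but not on $p$. The
field $v=\eps^\gamma u_\eps$ solves
\[
\partial_tv=\nu\eps^2\Delta(v^m),\qquad\nu=\eps^{-\gamma\kappa}\le1 .
\]
The variances of $v(0,x)$, $\eps\partial_iv(0,x)$ and $\varphi_\eps*v(0,x)$ are
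Riemann sums, which converge to positive finite limits. By (S1),
$\tn{v(r)}_p\le C\sqrt p$ for all $r\geq0$ and $p\ge1$. Since $m<1$, the
equation gives, for $h\in\,]0,1]$,
\begin{equation}\label{slow}
\tn{\varphi_{h\eps}*(v(r)-v(0))}_p\le C\nu r\,h^{-2}p^{m/2}.
\end{equation}

(i) With $h=1$ we get $\tn{v(t)}_p\ge c\sqrt p-Ctp^{m/2}\ge1$, for some $p>1$
which depends on $t$ but not on $\eps$. Since $\tn{v(t)}_{2p}$ is bounded,
H\"older's inequality bounds $\tn{v(t)}_1$ from below. By the Paley--Zygmund
inequality, $\|v(t)\|_1$ exceeds a positive constant with probability bounded
away from zero.

(ii) Now $\nu\to0$. By the $L^1$ contraction and translation invariance,
\[
\|v(r)-\varphi_{h\eps}*v(r)\|_1\le h\eps\|\nabla v(0)\|_1 .
\]
Taking $h=\nu^{1/3}$ in \eqref{slow}, we obtain
$\tn{v(r)-v(0)}_1\le C(1+r)\nu^{1/3}$. The variable $v(0,x)$ is Gaussian with
variance bounded from below. Hence $\mathbf P(|u_\eps(r)|\le K)\to0$ for every
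$r$ and $K$.

For $y\ge y'$ we have
$y^m-y'^{\,m}\le2\min\big((y-y')^m,|y'|^{m-1}(y-y')\big)$. So, for $f=\xi_\eps$,
H\"older's inequality gives
\[
\E\Sigma(t,\rho)\le2tK^{m-1}
+2\rho^{m-1}\int_0^t\mathbf P(|u_\eps(r)|\le K)^{1-m}\,dr .
\]
Thus $\E\Sigma(t,\rho)\to0$ for every $\rho>0$. By \eqref{c1} and \eqref{AB},
\[
\limsup_{\eps\to0}\tn{\hat u_\eps(t,k)-\hat\xi(k)}_2\le\rho+C|k|R^{s-1}.
\]
We let $\rho\to0$ and $R\to\infty$, and sum over $k$ by dominated convergence,
using \eqref{spectrum}.
\end{proof}

We turn to uniqueness.

\begin{theorem}\label{unique}
Suppose that $m>1-2/\gamma$. There is $b=b(d,m,s)>1$ such that, under the
hypothesis below, there is exactly one limit solution. It does not depend on
$\chi$, and the whole family $(u_\eps)$ converges to it.
\end{theorem}

\begin{hypothesis*}[\textbf{U}]
One of the following conditions holds.
\begin{description}
\item[(U1)] $\gamma<2$.
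\item[(U2)] There is a sequence $N_j\to\infty$ such that $q(k)=0$ for
$N_j<|k|\le N_j^b$.
\end{description}
\end{hypothesis*}

\begin{remark}
\begin{enumerate}
\item Case (U1), which contains white noise for $d\le3$, is a direct consequence
of the classical maximum principle. We claim no novelty for it.
\item In (U2) the sequence may be arbitrarily sparse, and $q$ may equal $1$ at
all other frequencies. The regularity of $\xi$ is then still exactly $-\gamma$.
\item For $q\equiv1$, $\gamma\ge2$ and $m\ne1$ we leave uniqueness open.
Estimate \eqref{influence} controls the random part of the influence of high
frequencies, but not their mean effect.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{unique}]
By Theorem \ref{exist}, it suffices to identify every limit solution in terms of
$\xi$ alone.

Assume (U1). Let $\mu=\hat\xi(0)$ and $\psi_\eps=\Delta^{-1}(\xi_\eps-\mu)$. By
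the equivalence of Gaussian moments, $\psi_\eps$ converges to
$\Delta^{-1}(\xi-\mu)$ in $L^p(\Omega;W^{\alpha,p})$ for all
$\alpha<2-\gamma$ and $p<\infty$. Hence it converges uniformly, in probability.
By Lemma \ref{potential}, $T^\mu_t$ extends to a contraction of $C(\T)$.
Therefore $u(t)=\mu+\Delta T_t^\mu\Delta^{-1}(\xi-\mu)$.

Assume (U2). Let $N=N_j$ and $K=N^{d+2}$. The event
$\Omega_N=\{\sum_{|k|\le N}|\hat\xi(k)|\le K\}$ belongs to $\mathcal F_N$ and
has probability at least $1-C/N$. With the constants of
Proposition \ref{stable}, we choose $\alpha$ so large that $\tau=N^{-\alpha}$
satisfies $K\le U(\tau)$ and $K\tau^c\le1/N$. We then choose $b$ so large that
$M=N^b$ satisfies $\tau^{-C}M^{-c}\le1/N$. Both exponents depend only on
$d,m,s$.

We apply that proposition conditionally on $\mathcal F_N$, with
$h=\Pi_N\xi_\eps$ and $f=\xi_\eps-h$. It gives
\[
\E\Big[1_{\Omega_N}\sup_{t\ge N^{-\alpha}}
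\|u_\eps(t)-S_t\Pi_N\xi_\eps\|_{H^{-1}}\Big]\le\frac CN .
\]
As $\eps\to0$, $\Pi_N\xi_\eps\to\Pi_N\xi$ uniformly. By (S3) and Fatou's lemma,
every limit solution satisfies $u(t)=\lim_jS_t\Pi_{N_j}\xi$ in $H^{-1}$, in
probability.
\end{proof}

\begin{corollary}\label{selfsim}
Let $m>\max(0,(d-4)/d)$. On some probability space there are a white noise $\xi$
on $\R^d$ and a distributional solution $u$ of $\partial_tu=\Delta(u^m)$ on
$]0,\infty[\,\times\R^d$ with the following properties. For every
$\phi\in C_c^\infty(\R^d)$, $\langle\phi,u(t)\rangle\to\langle\phi,\xi\rangle$
in $L^1(\Omega)$ as $t\to0$. For every $\lambda>0$,
\[
u_{(\lambda)}(t,x)=\lambda^{d/2}u\big(\lambda^{2+d(m-1)/2}t,\lambda x\big)
\]
has the same law as $u$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{selfsim}]
Take a limit solution on $\T$ with $q\equiv1$ and $s=0$, and extend it
periodically. For $\lambda\le1$, let $\pi_\lambda$ be the law of
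$(\lambda^{d/2}\xi(\lambda\,\cdot),u_{(\lambda)})$. On any fixed ball, the first
component is a white noise when $\lambda$ is small.

By stationarity, \eqref{up} and (S4) with $p=3$ are bounds per unit volume, and
they are compatible with the scaling. So, on each compact cylinder in $\{t>0\}$,
all moments of $u_{(\lambda)}$ and the second moment of
$\nabla(u_{(\lambda)}^{(m+2)/2})$ are bounded uniformly in $\lambda\le1$. Hence
$u_{(\lambda)}$ is locally bounded in probability in $L^{m+2}_tW_x^{\alpha,m+2}$
for $\alpha<2/(m+2)$. By the equation, the same holds in $H^1_tH_x^{-2}$. By the
Aubin--Lions lemma \cite{Si}, $(\pi_\lambda)$ is tight on
\[
H^{-d-2}_{\rm loc}\times
\big(L^{m+2}_{\rm loc}\cap C(]0,\infty[;H^{-3}_{\rm loc})\big).
\]
The scalings are homeomorphisms of this space. So any weak limit of
$\frac1T\int_0^T\pi_{e^{-r}}\,dr$, as $T\to\infty$, is scale invariant. It is
carried by solutions, and its first marginal is white noise. Inequality
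\eqref{tr1} is scale invariant for $s=0$, and passes to the limit by lower
semicontinuity. In it we let $t\to0$ and then $\rho\to0$.
\end{proof}

Finally we show that the choice of approximation matters.

\begin{proposition}\label{wild}
Let $m\ne1$, and let $f,g\in C^\infty(\T)$ have the same mean. There are smooth
$f_n$ with that mean such that $f_n\to f$ in $\mathcal C^{-\alpha}$ for every
$\alpha>2$, while $S_tf_n\to S_tg$ in the sense of distributions for every
$t>0$.
\end{proposition}

\begin{remark}
Let $\gamma\ge2$. By a diagonal argument, almost every realization of $\xi$ is
the limit, in all $\mathcal C^{-\alpha}$ with $\alpha>\gamma$, of smooth data
whose solutions converge to $S_tg$. Here $g$ is any smooth function with mean
$\hat\xi(0)$. This applies in particular to the fields of (U2).
\end{remark}

\section{Appendix}

\subsection{Proof of Proposition \ref{wild}}

We use an initial layer, as in the homogenization of oscillating initial data
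for fully nonlinear equations, see e.g.\ \cite{KL}.

\medskip
1) Let $\omega$ be periodic with $\Delta\omega\in L^\infty$, and let
$u(t)=S_t\Delta\omega$. Since $u$ has zero mean, Jensen's and Poincar\'e's
inequalities give
\[
\|u\|_{m+2}^{m+2}\le\iint|u(x)-u(y)|^{m+2}\,dx\,dy
\le C\|\nabla(u^{(m+2)/2})\|_2^2 .
\]
By (S4) and (S1), $u(t)\to0$ in every $L^p$, $p<\infty$, as $t\to\infty$. So the
oscillation of $T_t^0\omega$ tends to zero. By Lemma \ref{potential}, its
maximum is non-increasing and its minimum is non-decreasing. Hence $T^0_t\omega$
converges uniformly to a constant $\mathcal E(\omega)$.

The functional $\mathcal E$ is $1$-Lipschitz for the supremum norm, commutes
with the addition of constants, and is invariant under $T^0_t$. It is also
homogeneous, because
\begin{equation}\label{homog}
T_t^0(\lambda\omega)=\lambda\,T^0_{|\lambda|^{m-1}t}\,\omega,
\qquad\lambda\ne0 .
\end{equation}

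Suppose that $\mathcal E(\omega)=\int\omega$ for all smooth $\omega$. By density
this holds whenever $\Delta\omega\in L^\infty$. Then $\int T_t^0\omega$ is
constant in $t$, and differentiating at $t=0$ gives $\int(\Delta\omega)^m=0$.
Since $m\ne1$, this is false when $\Delta\omega$ equals $2$ on a third of $\T$
and $-1$ elsewhere. Consequently there is a smooth $\omega$ with
$\int\omega=0$ and $\mathcal E(\omega)=1$.

\medskip
2) Write $f=\mu+\Delta\psi$ and $g=f+\Delta h$. We set
\[
\psi_n(x)=\psi(x)+h(x)\,\omega(nx),\qquad f_n=\mu+\Delta\psi_n .
\]
The functions $\psi_n-\psi$ are uniformly bounded and tend weakly to zero. By
compact embedding, $f_n\to f$ in $\mathcal C^{-\alpha}$ for $\alpha>2$.

Fix $\theta>0$. By \eqref{homog} and the bound
$\|T^0_t\omega\|_\infty\le\|\omega\|_\infty$, there is $r>0$ such that
\[
\|T^0_r(\lambda\omega)-\lambda\|_\infty\le\theta
\qquad\text{for }|\lambda|\le\|h\|_\infty .
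\]
Since $\psi$ and $h$ are Lipschitz, there is $\mu'\ge\mu$ such that, for all
$n$, $x$ and $x_0$,
\[
\psi_n(x)\le\psi(x_0)+\theta+h(x_0)\,\omega(nx)
+\frac{\mu'-\mu}{2d}|x-x_0|^2 .
\]
Let $t_n=rn^{-2m}$. Lemma \ref{potential} and scaling give
\[
T^\mu_{t_n}\psi_n(x_0)\le\psi(x_0)+\theta
+T_r^{\mu'/n^2}\big(h(x_0)\omega\big)(nx_0).
\]
By (S1), $T_r^{\mu'/n^2}(\lambda\omega)-T_r^0(\lambda\omega)\to0$ in $L^1$,
uniformly for $|\lambda|\le\|h\|_\infty$. These functions have uniformly bounded
Laplacians, so the convergence holds in the supremum norm. Thus
$T^\mu_{t_n}\psi_n\le\psi+h+3\theta$ for large $n$. The lower bound
$T^\mu_{t_n}\psi_n\ge\psi+h-3\theta$ is proved in the same way.

By the contraction property,
$\|T^\mu_t\psi_n-T^\mu_{t-t_n}(\psi+h)\|_\infty\le3\theta$ for $t\ge t_n$. The
map $t\mapsto T^\mu_t(\psi+h)$ is Lipschitz for the supremum norm, and $\theta$
is arbitrary. So $T^\mu_t\psi_n\to T_t^\mu(\psi+h)$ uniformly on
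$[\tau,\infty[\,\times\T$ for every $\tau>0$. Taking Laplacians concludes the
proof. \qed

\end{document}
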